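\documentclass{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Maximal theorems for Cantor measures]{Maximal theorems for self-similar and self-conformal measures on the line}
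\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal operator formed from all dilates of a self-similar measure on the line is bounded on $L^p$ for some finite $p$, provided that the contraction ratios avoid a set of Hausdorff dimension zero. Polynomial Fourier decay is the only hypothesis needed. The same conclusion holds for every self-conformal measure whose defining system is not conjugate to a linear one. All these measures therefore satisfy a Lebesgue differentiation theorem. Examples include almost every central Cantor set, the sets of numbers with partial quotients in a finite alphabet, and the image of the middle-third set under a quadratic map. The main tool is a local smoothing estimate for spread-out measures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Lebesgue differentiation theorem with intervals replaced by the dilates of a fixed Cantor set. Such theorems are known for certain random sets. We prove them for self-similar measures, outside an exceptional set of contraction ratios of dimension zero, and for nonlinear self-conformal measures.

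We start from a principle in recent work of Orponen and Shmerkin \cite{OS} and of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. They call a family of directions \emph{spread out} if it avoids concentration at most scales, and they show that such a family, however small its dimension, does as well as the full circle in projection problems.

\subsection{Self-similar measures}

For a compactly supported probability measure $\mu$ on $\R$, write
\[
A_tf(x)=A^\mu_tf(x)=\int f(x+ty)\,d\mu(y),\qquad M_\mu f=\sup_{t>0}A_t|f|.
\]
We say that $\mu$ \emph{differentiates $L^p$} if $A_tf\to f$ almost everywhere as $t\downarrow0$, for every Borel function $f\in L^p(\R)$. Which singular measures do this? For spheres in higher dimensions, the answer comes from the maximal theorems of Stein \cite{St} and Bourgain \cite{Bo}. Rubio de Francia \cite{RdF} treated general measures with Fourier decay of order greater than $1/2$, but no singular measure on the line decays that fast.

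Answering a question of Aversa and Preiss, {\L}aba and Pramanik \cite{LP} constructed random Cantor measures of any dimension $s>2/3$ for which $M_\mu$ is bounded on $L^p$ when $p>(2-s)/s$. Shmerkin and Suomala \cite{SS} improved the exponents and reached every $s>1/2$, again with random measures. M\'ath\'e constructed Cantor sets for which no such theorem holds; see \cite[\S3]{Ke}.

The problem for self-similar measures is recorded as open by {\L}aba \cite[\S1]{La}, who traces it, in particular for the middle-third measure, to Aversa and Preiss. She proved bounds with a loss of derivatives for Cantor measures built from $\Lambda(p)$ digit sets. Hochman \cite{Ho} estimated the dimension of unions of dilates of porous sets. Recently, Brokering Pinilla, Iosevich and Krause \cite{BIK} proved differentiation for missing-digit measures along a lacunary sequence of dilations. As far as we know, no singular self-similar measure was known to differentiate $L^p$ for any finite $p$.

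A probability measure $\mu$ is \emph{self-similar} if $\mu=\sum_i w_i\,\varphi_i\mu$ for finitely many maps $\varphi_i(y)=r_iy+b_i$ with $0<|r_i|<1$, and weights $w_i>0$. We assume no separation condition.

\begin{theorem}\label{thm:ss}
Let $\mu$ be a self-similar measure on $\R$ such that $|\widehat\mu(\xi)|=O(|\xi|^{-\gamma})$ for some $\gamma>0$. Then there is $p_0<\infty$ such that, for all $p\ge p_0$, the operator $M_\mu$ is bounded on $L^p(\R)$ and $\mu$ differentiates $L^p$.
\end{theorem}

A theorem of Solomyak \cite{So}, which extends work of Erd\H{o}s and Kahane, shows that the hypothesis fails very rarely.

\begin{corollary}\label{cor:ss}
For each $k\ge2$ there is a set $\mathcal X_k\subset(0,1)^k$ of Hausdorff dimension zero with the following property. If $(r_1,\dots,r_k)\in(0,1)^k\setminus\mathcal X_k$, then the conclusion of Theorem \ref{thm:ss} holds for every self-similar measure with these ratios that is not a point mass. In particular, for all $\lambda\in(0,1/2)$ outside a set of dimension zero, it holds for every translate of the natural measure on the central Cantor set with ratio $\lambda$.
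\end{corollary}

Some exceptions are necessary: by Proposition \ref{prop:third}, almost every translate of the middle-third measure fails to differentiate even $L^\infty$. We do not settle the problem for the middle-third measure in its usual positions, on $[0,1]$ or symmetric about the origin. Our values of $p_0$ are large, and we do not try to optimize them.

\subsection{Nonlinear Cantor sets}

For nonlinear systems no parameters have to be discarded. Let $\Phi=(\varphi_i)$ be a finite family of $C^3$ maps $[0,1]\to[0,1]$ with $0<|\varphi_i'|<1$ and with no common fixed point. Let $X$ be its attractor. A probability measure $\nu$ on $[0,1]$ is \emph{self-conformal} for $\Phi$ if there are positive Lipschitz functions $w_i$ such that
\begin{equation}\label{eq:selfconformal}
\int f\,d\nu=\sum_i\int f(\varphi_i(y))\,w_i(y)\,d\nu(y)\qquad(f\in C[0,1]).
\end{equation}
We say that $\Phi$ is \emph{conjugate to linear} if there is a $C^2$ diffeomorphism $h$ from $[0,1]$ onto an interval such that $(h\circ\varphi_i\circ h^{-1})''=0$ on $h(X)$ for every $i$.

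\begin{theorem}\label{thm:nl}
Let $\nu$ be self-conformal for $\Phi$, let $g\in C^3[0,1]$ have nonvanishing derivative, and let $\mu=g\nu$. Assume one of the following:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Phi$ is not conjugate to linear;
\item the maps $\varphi_i$ are affine, the weights $w_i$ are constant, $g$ is real-analytic near $[0,1]$, and $g''/g'$ is not constant.
\end{enumerate}
Then the conclusion of Theorem \ref{thm:ss} holds for $\mu$.
\end{theorem}

This gives explicit examples of arbitrarily small dimension; see Section \ref{sec:examples}.

\subsection{A discretized formulation}

Both theorems rest on one estimate. Its hypothesis is a variant of the spread-out condition in \cite[Definition~1.5]{CSWZ}. We phrase it with partitions so that overlapping cylinders cause no trouble.

\begin{definition}[Trees and singular scales]
Let $\beta\in(0,1/10]$. A \emph{$\beta$-tree} consists of a real random variable $Y$ on a probability space $(\Omega,\PP)$, with $|Y|\le1/\beta$, and finite partitions $\cP_0=\{\Omega\},\cP_1,\cP_2,\dots$ into sets of positive probability. Each partition must refine the previous one, and
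\[
\diam Y(I)\le\beta^{-1}2^{-j}\qquad(I\in\cP_j).
\]
The scale $2^{-j}$ is \emph{singular} if $\Var(Y\mid I)<\beta^24^{-j}$ for some $I\in\cP_j$. The tree is \emph{spread out} if it has no singular scales.
\end{definition}

A function on $\R$ \emph{has frequency $N$} if its Fourier transform is supported in $\{N/2\le|\xi|\le2N\}$.

\begin{theorem}\label{thm:ls}
For each $\eta\in(0,1)$ there is $C_\eta>0$, and for each $\beta\in(0,1/10]$ there is an even integer $q=q(\beta,\eta)\ge1/\beta$, such that the following holds for $d\in\{1,2\}$ and all dyadic $N\ge2$.

Let $Y$ be a $\beta$-tree with $\fs$ singular scales in $[1/N,1]$. Let $(f_\omega)_{\omega\in\Omega}$ be a measurable family of $L^q$ functions of frequency $N$, and put
\[
F(x,t)=\E\, f_\omega\bigl(x+t_1Y(\omega)+\dots+t_dY(\omega)^d\bigr),\qquad(x,t)\in\R\times\R^d.
\]
Then
\[
\frac1N\sum_Q\sup_Q|F|^q\lesssim_{\beta,\eta}N^\eta\,\beta^{-C_\eta\fs}\;\E\|f_\omega\|_q^q,
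\]
where $Q$ runs over the dyadic cubes of side $1/N$ that meet $\R\times[-3,3]^d$.
\end{theorem}

For spread-out trees this is optimal up to the factor $N^\eta$: if $f_\omega=f$, the cubes at $t=0$ already contribute $\|f\|_q^q$.

\subsection{Proof strategy}

The theorems of \cite{OS,CSWZ} concern the sizes of sets, while we need cancellation and curves. We therefore take over their hypothesis and prove Theorem \ref{thm:ls} directly. The passage from local smoothing to maximal theorems goes back to \cite{MSS}. Iterating a one-scale inequality inside a thin frequency band is the method of Pramanik and Seeger \cite{PS}, which {\L}aba \cite{La} adapted to Cantor sets. Where she uses the $\Lambda(p)$ property, we use the flatness of high convolution powers of a spread-out measure; compare \cite{RS,AO}. For $d=2$ we add the Linnik--Karatsuba argument from Vinogradov's mean value theorem, in the decoupling form explained in \cite{CHLMRY}. See \cite{DF} for other decoupling estimates on regular subsets of the parabola.

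Theorem \ref{thm:ls} bounds $\sup_{1\le t\le2}|A_tf|$ at frequency $N$ with a small loss. This alone cannot give a maximal theorem, because it also applies to the measures in Proposition \ref{prop:third}. We turn the loss into a gain in two ways.

A self-similar measure is an average of convolutions $\nu_1*\nu_2$ in which both factors have few singular scales. This disintegration comes from \cite{GSSY}, and giving the two factors different tasks is an idea of Shmerkin \cite{Sh}. We apply Theorem \ref{thm:ls} to $\nu_2$. The factor $\nu_1$ improves integrability in $x$, as in \cite{Ch}. The extra integrability lets us use the Fourier decay of $\mu$ at fixed $t$, for a gain that does not depend on $\eta$.

In the nonlinear case, the small pieces of $\mu$ are quadratic images of model measures. The case $d=2$ shows that a given $f$ can have large averages for very few curvatures, while nonlinearity forces the curvatures of the pieces to vary. The case $d=1$ then reassembles the pieces. For a pure exponential $f$, this resembles the proofs of Fourier decay in \cite{BKS}.

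\subsection{Notation}

We write $e(x)=e^{2\pi ix}$, and $g\nu$ for the push-forward of $\nu$ by $g$. The symbol $\log$ denotes the logarithm to base $2$, and $\cD_r$ is the family of dyadic cubes of side $r$. The \emph{spectrum} of a function is the support of its Fourier transform.

Fix a smooth function $\zeta\colon\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $P_{\le N}$ be the operator with multiplier $\zeta(\xi/N)$, and let $P_N=P_{\le N}-P_{\le N/2}$. Fix also a Schwartz function $\psi\ge0$ on $\R$ with spectrum in $[-1,1]$ and with $\psi\ge1$ on $[-4,4]$.

\section{Band-limited functions and spread-out trees}

\subsection{Standard inequalities}

Let $k\le3$ and $1\le q<\infty$. Let $F$ be a bounded function on $\R^k$ with spectrum in $[-LN,LN]^k$. It equals its convolution with a Schwartz kernel at scale $1/N$, so H\"older's inequality gives
\begin{equation}\label{eq:locconst}
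|F(z)|^q\lesssim_{L,q}\int\frac{N^k\,|F(z')|^q}{(1+N|z-z'|)^{10}}\,dz'.
\end{equation}
Summing over cubes, we get
\begin{equation}\label{eq:sampling}
\sum_{Q\in\cD_{1/N}}\sup_Q|F|^q\lesssim_{L,q}N^k\|F\|_q^q.
\end{equation}

We also need Esseen's inequality. If $S$ is a random vector in $\R^d$, $z\in\R^d$ and $r_1,\dots,r_d>0$, then
\begin{equation}\label{eq:esseen}
\PP\bigl(|S_k-z_k|\le r_k\text{ for all }k\bigr)\lesssim_d r_1\cdots r_d\int_{\{|u_k|\le1/r_k\}}|\E\,e(u\cdot S)|\,du.
\end{equation}
It follows by applying Fourier inversion to $\prod_k\psi((S_k-z_k)/r_k)$.

\subsection{Reduction to a single scale}

Call $\mu$ \emph{smoothing} if there are $p\in[2,\infty)$ and $\eps>0$ such that
\begin{equation}\label{eq:smoothing}
\Bigl\|\sup_{1\le t\le2}|A_tP_Nf|\Bigr\|_p\lesssim N^{-\eps}\|f\|_p
\end{equation}
for all dyadic $N\ge2$ and all Schwartz functions $f$. The next lemma is standard; see \cite{Bo} and \cite[Lemma~1]{La}.

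\begin{lemma}\label{lem:reduction}
If $\mu$ is smoothing, then the conclusion of Theorem \ref{thm:ss} holds for $\mu$.
\end{lemma}

\begin{proof}
For $2^{-k}\le t\le2^{1-k}$, write $f=P_{\le2^k}f+\sum_{N\ge2}P_{2^kN}f$. Since $\mu$ has compact support, $|A_tP_{\le2^k}f|$ is at most a constant times the Hardy--Littlewood maximal function of $f$. Put $\widetilde P_N=P_{N/2}+P_N+P_{2N}$, so that $P_N=P_N\widetilde P_N$. Rescaling \eqref{eq:smoothing} gives
\[
\Bigl\|\sup_{k\in\Z}\ \sup_{2^{-k}\le t\le2^{1-k}}|A_tP_{2^kN}f|\Bigr\|_p^p
\lesssim N^{-\eps p}\sum_k\|\widetilde P_{2^kN}f\|_p^p\lesssim N^{-\eps p}\|f\|_p^p.
\]
The last step follows by interpolation between $p=2$ and $p=\infty$. Summing over $N$, we obtain $\|M_\mu f\|_p\lesssim\|f\|_p$ for nonnegative Schwartz functions.

Monotone convergence extends this to nonnegative lower semicontinuous functions, and taking majorants extends it to Borel functions. Jensen's inequality gives all larger $p$. Differentiation follows for finite $p$ because continuous functions are dense, and for $p=\infty$ because it is a local property.
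\end{proof}

\subsection{Cancellation at non-singular scales}

The variance condition enters the proof of Theorem \ref{thm:ls} only through the following lemma.

\begin{lemma}\label{lem:gap}
Let $Y$ be a $\beta$-tree, $J\in\cP_j$, $a\in Y(J)$ and $Z=2^j(Y-a)$. Let $R(z)=u_1z+u_2z^2$, with $U=\max\{|u_1|,|u_2|\}\ge1$. If no scale in $(2^{-j}\beta^5/(2U),2^{-j}]$ is singular, then
\[
\bigl|\E[e(R(Z))\mid J]\bigr|\le1-\beta^{26}.
\]
\end{lemma}

\begin{proof}
We condition on $J$ throughout. Thus $|Z|\le1/\beta$, and $|R'|\le3U/\beta$ on $[-1/\beta,1/\beta]$. If $|u_2|\ge\beta U/4$, then
\[
\E R'(Z)^2\ge4u_2^2\Var Z\ge\beta^4U^2/4.
\]
Otherwise $|u_1|=U$ and $|R'(Z)|\ge U/2$, so the same lower bound holds. Hence the event $G=\{|R'(Z)|\ge\beta^2U/4\}$ has probability at least $\beta^6/48$.

Choose $k$ with $\beta^{-5}U\le2^k<2\beta^{-5}U$, and let $I\in\cP_{j+k}$ be an atom in $J$ that meets $G$. The convex hull of $Z(I)$ has length at most $\beta^4/U$. On this interval $|R'|\ge\beta^2U/8$, and $R$ varies by at most $3\beta^3<1/2$. Let $Z,Z'$ be independent copies conditioned on $I$. Since $1-\cos2\pi s\ge8s^2$ for $|s|\le1/2$,
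\[
1-\bigl|\E[e(R(Z))\mid I]\bigr|^2\ge8\,\E\bigl(R(Z)-R(Z')\bigr)^2
\ge16\Bigl(\frac{\beta^2U}8\Bigr)^2\beta^24^{-k}\ge\frac{\beta^{16}}{16}.
\]
Averaging over all atoms gives the bound $1-\frac{\beta^6}{48}\cdot\frac{\beta^{16}}{32}\le1-\beta^{26}$.
\end{proof}

\section{Proof of Theorem \ref{thm:ls}}

\subsection{Parameter selection}

Let $C_0$ be a large absolute constant. For an integer $\ell$, put
\[
m=\lceil3/\eta\rceil,\qquad\alpha=1/m,\qquad K=2^\ell,\qquad n=\lceil3\beta^{-26}\ell\rceil,\qquad q=2nm.
\]
Then $q^2\beta^{-4}\lesssim m^2\ell^2\beta^{-56}$. We take $\ell=\lceil C'_\eta\log(1/\beta)\rceil$, with $C'_\eta$ so large in terms of $\eta$ that
\begin{equation}\label{eq:parameters}
K\ge2\beta^{-5},\qquad C_0q^2\beta^{-4}\le K^\alpha.
\end{equation}
The choice of $n$ gives $(1-\beta^{26})^{2n-1}\le K^{-3}$. Fix $C_\eta$, depending only on $\eta$, such that $K^9\le\beta^{-C_\eta}$.

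Split the frequency annulus by a smooth partition of unity with $O(K^2)$ members. At the cost of a constant depending on $\beta$ and $\eta$, we may assume that all the $f_\omega$ have spectrum in
\[
\{\xi:|\xi/\xi_0-1|\le K^{-2}\},\qquad\text{where }N/2\le|\xi_0|\le2N.
\]
Put $\chi(t)=\prod_{k\le d}\psi(t_k)$, and define
\[
F_\omega(x,t)=\chi(t)\,f_\omega\Bigl(x+\sum_{k\le d}t_kY(\omega)^k\Bigr),\qquad F_I=\E[F_\omega\mid I].
\]
The spectrum of $F_\omega$ lies in
\begin{equation}\label{eq:spectrum}
\bigl\{(\xi,\tau):|\xi/\xi_0-1|\le K^{-2},\ |\tau_k-\xi Y(\omega)^k|\le1\text{ for }k\le d\bigr\}.
\end{equation}
We follow the quantities
\[
\cE_j=\sum_{I\in\cP_{j\ell}}\PP(I)\|F_I\|_q^q,\qquad\cE_\infty=\|\chi\|_q^q\;\E\|f_\omega\|_q^q.
\]
We may assume $\cE_\infty<\infty$. By Jensen's inequality, $\cE_j\le\cE_{j+1}\le\cE_\infty$.

\subsection{The gain at one scale}

\begin{lemma}\label{lem:step}
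Let $j\ge0$, $\rho=K^{-j}$ and $1\le d'\le d$. Suppose that $N\rho^{d'}\ge K^2$ and that no scale in $(K^{-3}\rho,\rho]$ is singular. Then
\[
\cE_j\le\Theta\,\cE_{j+1}^{1-\alpha}\cE_{j+2}^\alpha,\qquad\text{where }\Theta=K^{\alpha-d'(d'+1)/2}.
\]
\end{lemma}

\begin{proof}
Implicit constants in this proof are absolute. Fix $J\in\cP_{j\ell}$. The letters $H$ and $I$ denote atoms of $\cP_{(j+1)\ell}$ and $\cP_{(j+2)\ell}$ contained in $J$, and $\E_H$, $\E_I$ denote averages over them with the conditional probabilities. Since $F_J=\E_HF_H$,
\begin{equation}\label{eq:karatsuba}
\int|F_J|^q\le\E_H\int|F_J|^{2n}|F_H|^{q-2n}.
\end{equation}
Fix $H$ and $a\in Y(H)$, and put $Z=(Y-a)/\rho$. Consider the first $d'$ of the linear forms
\[
L_1(\xi,\tau)=\frac{\tau_1-a\xi}{\xi_0\rho},\qquad L_2(\xi,\tau)=\frac{\tau_2-2a\tau_1+a^2\xi}{\xi_0\rho^2}.
\]
For $\omega\in J$ and $k\le d'$, on the set \eqref{eq:spectrum} we have
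\[
L_k=\frac\xi{\xi_0}Z(\omega)^k+O\Bigl(\frac1{\beta N\rho^k}\Bigr)=Z(\omega)^k+O(\beta^{-2}K^{-2}).
\]
On each $I$ the variable $Z$ varies by at most $\beta^{-1}K^{-2}$, and on $H$ we have $|Z|\le\beta^{-1}K^{-1}$. Therefore
\begin{equation}\label{eq:forms}
\begin{aligned}
L_k&=Z(\omega)^k+O(\beta^{-2}K^{-2})&&\text{on the spectrum of $F_I$, for any $\omega\in I$},\\
L_k&=O(\beta^{-2}K^{-k})&&\text{on the spectrum of $F_H$}.
\end{aligned}
\end{equation}

Let $\omega_1,\dots,\omega_{2n}$ be independent samples from $J$. Let $I_i$ be the atom containing $\omega_i$, and let $Z_i=Z(\omega_i)$. Then
\begin{equation}\label{eq:expand}
\int|F_J|^{2n}|F_H|^{q-2n}=\E\int\prod_{i\le n}F_{I_i}\prod_{i>n}\overline{F_{I_i}}\;|F_H|^{q-2n}.
\end{equation}
As $q-2n$ is even, the integrand is a product of $q$ band-limited $L^q$ functions. Its integral vanishes unless the sum of their spectra contains the origin. By \eqref{eq:forms}, this forces
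\begin{equation}\label{eq:event}
\Bigl|\sum_{i\le n}Z_i^k-\sum_{i>n}Z_i^k\Bigr|\le r_k:=Cq\beta^{-2}K^{-k}\qquad(1\le k\le d'),
\end{equation}
with an absolute constant $C\ge1$.

Fix any one of the $\omega_i$, and apply \eqref{eq:esseen} to the sum of the remaining $2n-1$ terms. Since $1/r_k\le K^2$, Lemma \ref{lem:gap} applies to every $u$ in the domain of integration outside $[-1,1]^{d'}$. By \eqref{eq:parameters}, the conditional probability of \eqref{eq:event} is at most
\[
O\bigl(r_1\cdots r_{d'}+(1-\beta^{26})^{2n-1}\bigr)\le C_0q^2\beta^{-4}K^{-d'(d'+1)/2}\le\Theta.
\]
Now restrict the expectation in \eqref{eq:expand} to the event \eqref{eq:event}, and use the inequality $\prod_i|F_{I_i}|\le\frac1{2n}\sum_i|F_{I_i}|^{2n}$. Together with \eqref{eq:karatsuba}, this gives
\[
\int|F_J|^q\le\Theta\;\E_H\E_I\int|F_I|^{\alpha q}|F_H|^{(1-\alpha)q}.
\]
Average over $J$ and apply H\"older's inequality.
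\end{proof}

\subsection{Iteration}

Write $N=K^h$. For each integer $j$ with $0\le j\le h-3$, take $d'=2$ if $d=2$ and $2j\le h-3$, and take $d'=1$ otherwise. Then $NK^{-jd'}\ge K^2$, and the numbers $d'(d'+1)/2$ add up to at least $d(h-3)$.

Let $\Theta_j=1$ if $(K^{-j-3},K^{-j}]$ contains a singular scale. Otherwise let $\Theta_j$ be the constant in Lemma \ref{lem:step}. By monotonicity in the first case, and by the lemma in the second,
\begin{equation}\label{eq:telescoping}
\cE_j\cE_{j+1}^\alpha\le\Theta_j\,\cE_{j+1}\cE_{j+2}^\alpha.
\end{equation}
Each singular scale affects at most three values of $j$, and costs at most $K^3$ at each. Hence $\prod_j\Theta_j\le K^{6+9\fs}N^{\alpha-d}$. Chaining the inequalities \eqref{eq:telescoping} gives $\cE_0^{1+\alpha}\le\cE_\infty^{1+\alpha}\prod_j\Theta_j$, and so
\[
\|\chi F\|_q^q=\cE_0\le K^{6+9\fs}N^{3\alpha-d}\cE_\infty\le K^6\beta^{-C_\eta\fs}N^{\eta-d}\cE_\infty.
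\]
The spectrum of $\chi F$ lies in a cube of side $O(\beta^{-2}N)$ about the origin, and $\chi\ge1$ on the cubes in the statement. Theorem \ref{thm:ls} now follows from \eqref{eq:sampling}. \qed

\subsection{Two consequences}

In both corollaries $q=q(\beta,\eta)$, and the implicit constants depend only on $\beta$ and $\eta$.

\begin{corollary}\label{cor:positive}
Let $Y$ be a spread-out $\beta$-tree. Let $(G_\omega)$ be a measurable family of nonnegative functions that are constant on the intervals of $\cD_{1/N}$. Then
\[
\int\sup_{1\le t\le2}\bigl(\E\,G_\omega(x+tY(\omega))\bigr)^q\,dx\lesssim N^{2\eta}\,\E\|G_\omega\|_q^q.
\]
\end{corollary}

\begin{proof}
We have $G_\omega\le G'_\omega:=G_\omega*N\psi(N\,\cdot)$. The function $G'_\omega$ is the sum of $P_{\le1}G'_\omega$ and the pieces $P_{N'}G'_\omega$ with $2\le N'\le N$. Apply Theorem \ref{thm:ls} with $d=1$ to each of these $\log N$ pieces. For the remaining term, \eqref{eq:sampling} shows that $\sup_{|z|\le2/\beta}|P_{\le1}G'_\omega(\cdot+z)|$ has $L^q$ norm $\lesssim\|G_\omega\|_q$. The triangle inequality finishes the proof.
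\end{proof}

\begin{corollary}\label{cor:integrated}
Let $\nu$ be the law of a $\beta$-tree with $\fs$ singular scales in $[1/N,1]$, and let $\Lambda=\beta^{-C_\eta\fs}$. For every $f\in L^q$ of frequency $N$,
\[
\int_{-3}^3\|A^\nu_tf\|_q^q\,dt\lesssim N^{\eta-1}\Lambda\|f\|_q^q.
\]
Moreover, $\int_{|\xi|\le12N}|\widehat\nu(\xi)|^q\,d\xi\lesssim N^\eta\Lambda$.
\end{corollary}

\begin{proof}
The first bound is immediate from Theorem \ref{thm:ls} with $d=1$. For the second, replace $N$ by $4N$, which adds at most two singular scales, and take $f(x)=e(4Nx)\psi(x/L)$. As $L\to\infty$, the ratio $\|A^\nu_tf\|_q/\|f\|_q$ tends to $|\widehat\nu(4Nt)|$. Apply Fatou's lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:ss}}

Constants in this section may depend on $\mu$ and on the system that defines it. We may assume $\gamma\le1$.

\subsection{Random convolutions}

Since $\mu$ is not a point mass, two of the maps have different fixed points and so do not commute. Their two compositions have the same ratio and the same weight. After passing to the second iterate of the system and relabeling, we may therefore assume
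\[
r_1=r_2,\qquad w_1=w_2,\qquad b:=b_2-b_1\ne0.
\]
The measure $\mu$ is the law of $\sum_nr_{i_1}\cdots r_{i_{n-1}}b_{i_n}$, where the letters $i_n$ are independent with distribution $(w_i)$. Let $\sigma$ be the random sequence obtained by changing each letter $2$ into $1$. Let $n_1<n_2<\cdots$ be the positions of the letter $1$ in $\sigma$, and put
\[
\lambda_k=r_{\sigma_1}\cdots r_{\sigma_{n_k-1}},\qquad\lambda_{-1}=\lambda_0=1.
\]
Given $\sigma$, the series has the law of $Y_1+Y_2$, where
\[
Y_1=b\sum_{k\text{ odd}}\epsilon_k\lambda_k,\qquad Y_2=y_\sigma+b\sum_{k\text{ even}}\epsilon_k\lambda_k.
\]
Here $k\ge1$, the $\epsilon_k$ are independent and uniform on $\{0,1\}$, and $y_\sigma$ is bounded and depends only on $\sigma$. Writing $\nu_i^\sigma$ for the law of $Y_i$ given $\sigma$, we have
\begin{equation}\label{eq:disintegration}
\mu=\E_\sigma\,(\nu_1^\sigma*\nu_2^\sigma).
\end{equation}

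Fix $\sigma$ and $i$. Let $\cP_j$ be generated by those $\epsilon_k$ that occur in $Y_i$ and have $|\lambda_k|>2^{-j}$. Since $|\lambda_{k+1}|\le|r_1\lambda_k|$ for $k\ge1$, this makes $Y_i$ a $\beta$-tree for every $\beta\le\beta_0$, where $\beta_0>0$ does not depend on $\sigma$. Let $\fs_i(\beta)$ be its number of singular scales in $[1/N,1]$.

\begin{lemma}\label{lem:moment}
There are $c,C>0$ such that
\[
\E_\sigma\exp(\eps\,\fs_i(\beta))\le N^{C\eps\beta^c}\qquad(i=1,2,\ \ \beta\le\beta_0,\ \ 0<\eps\le c,\ \ N\ge2).
\]
\end{lemma}

\begin{proof}
Let $k\ge1$ range over the indices with the parity of $i$, and put $G_k=\log|\lambda_{k-2}/\lambda_k|$. The blocks of $\sigma$ between consecutive letters $1$ are independent, and their lengths are geometrically distributed. So these $G_k$ are independent and have uniform exponential tails.

Given $j$, let $k$ be the first index with $|\lambda_k|\le2^{-j}$. Then $|\lambda_{k-2}|\ge2^{-j}$, and the variance of $Y_i$ on each atom of $\cP_j$ is at least $b^2\lambda_k^2/4$. Thus $2^{-j}$ can be singular only if $G_k>L:=\log(|b|/2\beta)$. Each $k$ arises from at most $G_k+1$ values of $j$, and $2^j\le N$ forces $k\lesssim\log N$. It follows that
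\[
\fs_i(\beta)\le\sum_{k\lesssim\log N}V_k,\qquad V_k=(G_k+1)\mathbf 1_{\{G_k>L\}}.
\]
If $c$ is small and $\eps\le c$, the tail bound gives
\[
\E e^{\eps V_k}\le1+\eps\,\E[V_ke^{\eps V_k}]\le1+O(\eps\beta^c).
\]
Multiply these inequalities.
\end{proof}

\subsection{Parameter selection}

We choose the parameters in the following order:
\[
\eta_1=\frac\gamma2\ \longrightarrow\ \beta_1\ \longrightarrow\ \theta=\frac2{q(\beta_1,\eta_1)}\ \longrightarrow\ \eta_2=\frac{\theta\gamma}4\ \longrightarrow\ \beta_2\ \longrightarrow\ q=q(\beta_2,\eta_2).
\]
With $c,C$ from Lemma \ref{lem:moment}, take each $\beta_i\le\beta_0$ so small that $CC_{\eta_i}\beta_i^c\ln(1/\beta_i)\le\eta_i$. Since $q\ge1/\beta_2$, we can also take $\beta_2$ so small that $2C_{\eta_i}\ln(1/\beta_i)\le cq$ for both values of $i$. For $\Lambda_i=\beta_i^{-C_{\eta_i}\fs_i(\beta_i)}$, the lemma then gives
\begin{equation}\label{eq:Lambda}
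\E_\sigma\Lambda_i^a\le N^{a\eta_i}\qquad(0<a\le2/q).
\end{equation}
Finally, put $p=q/(1-\theta)$. We will prove \eqref{eq:smoothing} with this exponent.

\subsection{A mixed-norm estimate}

Let $t\in[1/2,3]$. The second bound in Corollary \ref{cor:integrated} controls the multiplier of $A_t^{\nu_1^\sigma}P_{\le2N}$ in $L^{2/\theta}$. By the inequalities of Hausdorff--Young and H\"older, this operator maps $L^2$ to $L^{2/(1-\theta)}$ with norm $\lesssim(N^{\eta_1}\Lambda_1)^{\theta/2}$. Its norm on $L^\infty$ is $O(1)$. Interpolating, we find that for every $g\in L^q$ of frequency $N$,
\[
\|A_t^{\nu_1^\sigma}g\|_p\lesssim(N^{\eta_1}\Lambda_1)^{\theta/q}\|g\|_q.
\]
Take $g=A_t^{\nu_2^\sigma}P_Nf$ and use the first bound in Corollary \ref{cor:integrated}:
\[
\Bigl(\int_{1/2}^3\|A_t^{\nu_1^\sigma*\nu_2^\sigma}P_Nf\|_p^q\,dt\Bigr)^{1/q}\lesssim(N^{\eta_1}\Lambda_1)^{\theta/q}(N^{\eta_2-1}\Lambda_2)^{1/q}\|f\|_q.
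\]
The constant does not depend on $\sigma$. By Cauchy--Schwarz and \eqref{eq:Lambda},
\[
\E_\sigma\bigl[\Lambda_1^{\theta/q}\Lambda_2^{1/q}\bigr]\le N^{(\theta\eta_1+\eta_2)/q}.
\]
So \eqref{eq:disintegration} and Minkowski's inequality give
\begin{equation}\label{eq:mixed}
\int_{1/2}^3\|A_tP_Nf\|_p^q\,dt\lesssim N^{-1+2\theta\eta_1+2\eta_2}\|f\|_q^q=N^{-1+3\theta\gamma/2}\|f\|_q^q.
\end{equation}

\subsection{Conclusion of the proof}

We now use the Fourier decay. For $t\in[1/2,3]$, interpolation between $L^2$ and $L^\infty$ gives $\|A_tP_Nf\|_p\lesssim N^{-2\gamma/p}\|f\|_p$. Raise this to the power $p-q=\theta p$ and combine it with \eqref{eq:mixed}. If $f$ is supported in a unit interval, then $\|f\|_q\le\|f\|_p$, and we obtain
\begin{equation}\label{eq:gain}
\int_{1/2}^3\|A_tP_Nf\|_p^p\,dt\lesssim N^{-1-\theta\gamma/2}\|f\|_p^p.
\end{equation}
Outside a fixed bounded interval, the kernel of $A_tP_N$ is $O(N^{-10}|x|^{-10})$. Splitting $f$ along unit intervals therefore extends \eqref{eq:gain} to all $f\in L^p$.

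For fixed $x$, the function $t\mapsto A_tP_Nf(x)$ has spectrum in an interval of length $O(N)$ about the origin. Apply \eqref{eq:locconst} to it and integrate in $x$. For $t\notin[1/2,3]$, use the trivial bound $\|A_tP_Nf\|_p\lesssim\|f\|_p$. The result is
\[
\Bigl\|\sup_{1\le t\le2}|A_tP_Nf|\Bigr\|_p^p\lesssim N\int_{1/2}^3\|A_tP_Nf\|_p^p\,dt+N^{-9}\|f\|_p^p\lesssim N^{-\theta\gamma/2}\|f\|_p^p.
\]
Thus $\mu$ is smoothing, and Lemma \ref{lem:reduction} completes the proof. \qed

\section{Proof of Theorem \ref{thm:nl}}

Constants in this section may depend on $\Phi$, the weights, $\nu$ and $g$.

\subsection{Cylinders}

For a word $u=u_1\cdots u_n$, put $\varphi_u=\varphi_{u_1}\circ\cdots\circ\varphi_{u_n}$ and $g_u=g\circ\varphi_u$. Define $w_u$ by the rule $w_{uv}=(w_u\circ\varphi_v)w_v$, and let $m_u=\int w_u\,d\nu$. Write $\cN h=h''/h'$, so that
\begin{equation}\label{eq:chain}
\cN(h_1\circ h_2)=\bigl((\cN h_1)\circ h_2\bigr)\,h_2'+\cN h_2.
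\end{equation}
Summing geometric series gives the usual distortion bounds. Uniformly in $u$, the functions $\log w_u$ and $\log|\varphi_u'|$ are Lipschitz, and $\cN g_u$ is bounded in $C^1$. In particular,
\begin{equation}\label{eq:distortion}
w_u\sim m_u,\qquad m_{uv}\sim m_um_v,\qquad|g_u''|+|g_u'''|\lesssim|g_u'|\sim\|\varphi_u'\|_\infty.
\end{equation}

By \eqref{eq:selfconformal}, $\sum_im_{ui}=m_u$. So there is a probability measure $\PP$ on the space $\Omega$ of infinite words that gives mass $m_u$ to the cylinder $[u]$. Let $Y\colon\Omega\to X$ be the coding map. Its law is $\nu$, and its law conditioned on $[u]$ is the image under $\varphi_u$ of $m_u^{-1}w_u\,d\nu$.

For $0<\rho\le1$, let $\cU(\rho)$ consist of the words $u$ with $\|\varphi_u'\|_\infty\le\rho$ that have no proper prefix with this property. Their cylinders partition $\Omega$, and $|\varphi_u'|\sim\rho$ for each of them. Let $\cP_j$ be the partition given by $\cU(2^{-j})$. The measure $\nu$ has positive variance, because the maps have no common fixed point. Hence $Y$ has variance $\gtrsim4^{-j}$ on each atom of $\cP_j$. More generally, if $h\colon[0,1]\to\R$ is bi-Lipschitz, then $h(Y)$ is a spread-out $\beta$-tree, where $\beta$ depends on $h$ only through $\|h\|_\infty$ and the bi-Lipschitz constant.

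\subsection{Non-concentration of curvature}

For a left-infinite word $\mathbf a=\cdots a_2a_1$, formula \eqref{eq:chain} shows that $\cN\varphi_{a_n\cdots a_1}$ converges uniformly to a continuous function $\kappa_{\mathbf a}$. The next lemma is a form of the familiar link between nonlinearity and uniform non-integrability; compare \cite{ARW,BS}.

\begin{lemma}\label{lem:conjugacy}
The system $\Phi$ is conjugate to linear if and only if all the functions $\kappa_{\mathbf a}$ agree on $X$.
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, a diffeomorphism $h$ has the required property exactly when $\cN(h\circ\varphi_i)=\cN h$ on $X$ for all $i$. In that case $\cN(h\circ\varphi_u)=\cN h$ on $X$ for all words $u$, and passing to the limit gives $\kappa_{\mathbf a}=\cN h$ on $X$. Conversely, if the $\kappa_{\mathbf a}$ agree on $X$, fix $\mathbf a$ and solve $\cN h=\kappa_{\mathbf a}$. Then $\cN(h\circ\varphi_i)=\kappa_{\mathbf ai}$, which equals $\cN h$ on $X$.
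\end{proof}

\begin{lemma}\label{lem:curvature}
Under either hypothesis of Theorem \ref{thm:nl}, there is $c\in(0,1]$ such that
\[
\sum_{u\in\cU(\rho):\ \cN g_u(y)\in I}m_u\lesssim\rho^c
\]
for all $\rho\in(0,1)$, all $y\in[0,1]$ and all intervals $I$ of length $\rho^2$.
\end{lemma}

\begin{proof}
Let $S$ be the set of words in the sum. We may assume that $\rho$ is small.

(i) By Lemma \ref{lem:conjugacy}, there are $\mathbf a,\mathbf a'$, a word $v_0$ and $c_1>0$ such that $|\kappa_{\mathbf a}-\kappa_{\mathbf a'}|\ge3c_1$ on $\varphi_{v_0}([0,1])$. By \eqref{eq:chain}, we can choose suffixes $s,s'$ of $\mathbf a,\mathbf a'$, of equal length, such that $|\cN g_{us}-\kappa_{\mathbf a}|\le c_1$ and $|\cN g_{us'}-\kappa_{\mathbf a'}|\le c_1$ for every word $u$. Put $a=sv_0$ and $a'=s'v_0$. Let $L$ be their length, and let $\lambda=\min_i\min|\varphi_i'|$. Using \eqref{eq:chain} again, we get
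\begin{equation}\label{eq:separation}
|\cN g_{uav}(y)-\cN g_{u'a'v}(y)|\ge c_1\lambda^{L+|v|}\qquad\text{for all words }u,u',v.
\end{equation}
Let $k$ be the largest integer with $\lambda^{kL}\ge\rho$. The words in $\cU(\rho)$ have lengths between $kL$ and $O(\log(1/\rho))$. If $|v|<kL$, the right side of \eqref{eq:separation} exceeds $\rho^2$. So at most one of $av$ and $a'v$ is a suffix of a word in $S$.

Fix a length $n\ge kL$, and read the random word $\omega_1\cdots\omega_n$ from right to left in blocks of $L$ letters. By \eqref{eq:distortion}, whatever has been read so far, the next block equals $a$ with conditional probability at least some $c_2>0$, and likewise for $a'$. Thus $\PP(\omega_1\cdots\omega_n\in S)\le(1-c_2)^k$. Since $k\gtrsim\log(1/\rho)$, summing over the possible lengths proves the claim.

(ii) Here $\varphi_u'$ is a constant $r_u$, and $\cN g_u(y)=r_u\cdot(\cN g)(\varphi_u(y))$. On $\cU(\rho)$, the ratio $r_u$ takes at most $(\log(1/\rho))^{O(1)}$ values. For each value, the condition $u\in S$ confines $(\cN g)(\varphi_u(y))$ to an interval of length $O(\rho)$. Since $\cN g$ is analytic and not constant, the intervals $\varphi_u([0,1])$ then lie in a fixed union of $O(1)$ intervals of length $O(\rho^{c_3})$, for some $c_3>0$. It remains to use the bound $\nu(B(z,r))\lesssim r^{c_4}$, which holds with some $c_4>0$ for every self-similar measure other than a point mass \cite[Proposition~2.2]{FL}.
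\end{proof}

\subsection{Quadratic models}

Let $f$ be a Schwartz function of frequency $N$. We may assume that $N$ is large, since for bounded $N$ the estimate \eqref{eq:smoothing} follows from \eqref{eq:sampling}. Put
\[
\rho=N^{-1/9},\qquad r=\rho^3,\qquad\eta=c/36,
\]
with $c$ from Lemma \ref{lem:curvature}. From now on $u\in\cU(\rho)$ and $v\in\cU(r)$, so the cylinders $[uv]$ partition $\Omega$.

Let $y_v=\varphi_v(0)$ and $h_v=(\varphi_v-y_v)/r$. The maps $h_v$ are uniformly bi-Lipschitz, and $|h_v|\le1$. So there is $\beta$, independent of $N$, such that $W=g(Y)$ and all the $h_v(Y)$ are spread-out $\beta$-trees. Let $q=q(\beta,\eta)$, and define
\[
F_v(z,s_1,s_2)=\frac1{m_v}\int f\bigl(z+s_1h_v(y)+s_2h_v(y)^2\bigr)\,w_v(y)\,d\nu(y).
\]
Theorem \ref{thm:ls}, with $d=2$ and $f_\omega=m_v^{-1}w_v(Y(\omega))f$, gives
\begin{equation}\label{eq:model}
\frac1N\sum_Q\sup_Q|F_v|^q\lesssim N^\eta\|f\|_q^q.
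\end{equation}
The point of this construction is that $F_v$ does not depend on $u$.

Put $b_{uv}=rg_u'(y_v)$ and $\kappa_{uv}=\frac r2\,\cN g_u(y_v)$. Then $|b_{uv}|\sim\rho^4$ and $|\kappa_{uv}|\lesssim1$. Since $\rho r^3=\rho/N$, Taylor's formula and the distortion bounds give
\[
\begin{aligned}
g_{uv}(y)&=g_u(y_v)+b_{uv}\bigl(h_v(y)+\kappa_{uv}h_v(y)^2\bigr)+O(\rho/N),\\
w_{uv}(y)&=w_u(y_v)w_v(y)\bigl(1+O(r)\bigr).
\end{aligned}
\]
Let $f^*$ be the step function that equals $\sup_{3I}(|f|+|f'|/N)$ on each $I\in\cD_{1/N}$. By \eqref{eq:sampling} and Bernstein's inequality, $\|f^*\|_q\lesssim\|f\|_q$. Insert the two expansions into the identity
\[
A_tf(x)=\sum_{u,v}\int f(x+tg_{uv}(y))\,w_{uv}(y)\,d\nu(y).
\]
For $1\le t\le2$, this gives
\begin{equation}\label{eq:pieces}
|A_tf(x)|\lesssim\sum_{u,v}m_{uv}\bigl|F_v\bigl(x+tg_u(y_v),\,tb_{uv},\,tb_{uv}\kappa_{uv}\bigr)\bigr|+\rho\,\E f^*(x+tW).
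\end{equation}

\subsection{Conclusion of the proof}

For $\omega\in[uv]$, let $\Delta_\omega=W(\omega)-g_u(y_v)$, so that $|\Delta_\omega|\lesssim|b_{uv}|$. Let $G_\omega$ be the step function whose value on $I\in\cD_{1/N}$ is
\[
\sup_{z\in I}\ \sup_{1\le t\le2}\bigl|F_v\bigl(z-t\Delta_\omega,\,tb_{uv},\,tb_{uv}\kappa_{uv}\bigr)\bigr|.
\]
Then \eqref{eq:pieces} implies
\begin{equation}\label{eq:majorant}
|A_tf(x)|\lesssim\E\,(G_\omega+\rho f^*)(x+tW(\omega))\qquad(1\le t\le2).
\end{equation}

Let $\mathcal Q_{uv}$ be the family of cubes in $\cD_{1/N}$ that meet the strip
\[
\R\times\{(tb_{uv},tb_{uv}\kappa_{uv}):1\le t\le2\}.
\]
As $N$ is large, all these cubes occur in \eqref{eq:model}. Suppose that $(z-t\Delta_\omega,tb_{uv},tb_{uv}\kappa_{uv})$ lies in a given cube $Q$. The second coordinate determines $t$ up to $1/(N|b_{uv}|)$, and hence determines $t\Delta_\omega$ up to $O(1/N)$. The first coordinate then confines $z$ to $O(1)$ intervals of $\cD_{1/N}$. Therefore
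\begin{equation}\label{eq:G}
\|G_\omega\|_q^q\lesssim\frac1N\sum_{Q\in\mathcal Q_{uv}}\sup_Q|F_v|^q\qquad(\omega\in[uv]).
\end{equation}

Now fix $v$ and $Q$. If $Q\in\mathcal Q_{uv}$, the ratio of the last two coordinates determines $\kappa_{uv}$ up to $O(1/(N\rho^4))=O(\rho^5)$. So $\cN g_u(y_v)$ lies in an interval of length $O(\rho^2)$ that depends only on $v$ and $Q$. By Lemma \ref{lem:curvature}, these words $u$ have total mass $O(\rho^c)$. Using \eqref{eq:G}, \eqref{eq:distortion} and \eqref{eq:model}, we get
\[
\E\|G_\omega\|_q^q\lesssim\sum_vm_v\,\frac1N\sum_Q\sup_Q|F_v|^q\sum_{u:\ Q\in\mathcal Q_{uv}}m_u\lesssim\rho^cN^\eta\|f\|_q^q.
\]
Finally, apply Corollary \ref{cor:positive} to \eqref{eq:majorant}:
\[
\Bigl\|\sup_{1\le t\le2}|A_tf|\Bigr\|_q^q\lesssim N^{2\eta}(\rho^cN^\eta+\rho^q)\|f\|_q^q\lesssim N^{-c/36}\|f\|_q^q.
\]
Thus $\mu$ is smoothing, and Lemma \ref{lem:reduction} completes the proof. \qed

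\begin{remark}
Testing \eqref{eq:smoothing} on $e(Nx)\psi(x/L)$, with $L\to\infty$, shows that every smoothing measure has polynomial Fourier decay. So a self-similar measure is smoothing if and only if it has such decay. For nonlinear self-conformal measures, the Fourier decay itself was known; see \cite{ARW,BS}.
\end{remark}

\section{Examples and applications}\label{sec:examples}

\subsection{Typical ratios and the proof of Corollary \ref{cor:ss}}

Solomyak's theorem \cite{So} provides a set $\mathcal X_k\subset(0,1)^k$ of Hausdorff dimension zero with the following property. For every vector of ratios outside $\mathcal X_k$, all positive weights, and all translations for which the maps have no common fixed point, the self-similar measure has polynomial Fourier decay. Theorem \ref{thm:ss} now gives the first assertion. For the second, note that $\{\lambda:(\lambda,\lambda)\in\mathcal X_2\}$ has dimension zero, and that a translate of a self-similar measure is self-similar with the same ratios. \qed

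\subsection{Explicit Cantor sets}

\begin{corollary}
The conclusion of Theorem \ref{thm:ss} holds for every translate of the following measures:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the normalized Hausdorff measure, in its dimension $s$, on the set of irrationals in $[0,1]$ whose partial quotients all lie in a given finite set $\mathcal A$ with $|\mathcal A|\ge2$;
\item the image of the middle-third Cantor measure on $[0,1]$ under $y\mapsto(1+y)^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), let $\Phi$ consist of the twofold compositions of the maps $y\mapsto1/(a+y)$, $a\in\mathcal A$. It is classical that the Hausdorff measure of the attractor is positive and finite. The first-level pieces are disjoint, so \eqref{eq:selfconformal} holds with $w_i=|\varphi_i'|^s$. For the constant word $\mathbf a=\cdots aa$, a computation with M\"obius maps gives
\[
\kappa_{\mathbf a}(y)=-\frac2{y+(a+\sqrt{a^2+4})/2}.
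\]
Different letters give different values at every point. By Lemma \ref{lem:conjugacy}, Theorem \ref{thm:nl}(i) applies, with $g$ a translation. For (ii), use Theorem \ref{thm:nl}(ii), since $g''/g'=1/(1+y)$.
\end{proof}

With $\mathcal A=\{a,a+1\}$ and $a$ large, the dimension in (i) is as small as we like.

\subsection{Unions of dilates}

Keleti \cite[\S3]{Ke} discusses which Cantor sets $X$ admit a null set containing a dilate of $X$ about every point. For the sets in this paper there is no such null set.

\begin{corollary}
Let $\mu$ be as in Theorem \ref{thm:ss} or Theorem \ref{thm:nl}. Suppose that, for each $x$ in a set of positive Lebesgue measure, the set $B\subset\R$ contains $x+t\spt\mu$ for some $t>0$. Then $B$ is not Lebesgue null.
\end{corollary}

\begin{proof}
Otherwise $B$ lies in a Borel null set $B'$, and $M_\mu\mathbf 1_{B'}=0$ almost everywhere. But $M_\mu\mathbf 1_{B'}=1$ at each of the given points $x$.
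\end{proof}

\subsection{Translates of the middle-third set}

Our last example shows that the decay hypothesis cannot be dropped from Theorem \ref{thm:ss}, and that affine maps $g$ must be excluded in Theorem \ref{thm:nl}(ii). Let $\mathcal C\subset[0,1]$ be the middle-third Cantor set.

\begin{proposition}\label{prop:third}
Suppose that $(3^na)_{n\ge0}$ is dense modulo $1$, as it is for almost every $a\in\R$. Then no probability measure $\mu$ on $a+\mathcal C$ differentiates $L^\infty$. In particular, $M_\mu$ is unbounded on $L^p$ for every $p<\infty$.
\end{proposition}

\begin{proof}
Let $E_k$ be the closed $3^{-k}$-neighborhood of $\mathcal C+\Z$. It has period $1$ and density at most $3(2/3)^k$. Choose $n_k$ such that $\{3^na:0\le n\le n_k\}$ is $3^{-k}$-dense modulo $1$. Put $s_k=3^{-n_k-k}$ and $E=\bigcup_{k\ge8}s_kE_k$. Then $|E\cap[0,1]|\le9(2/3)^8<1/2$.

Given $x\in\R$ and $k\ge8$, choose $n\le n_k$ such that $x/s_k+3^na$ is within $3^{-k}$ of an integer. Let $t=3^ns_k$, so that $t\le3^{-k}$. Since $3^n\mathcal C\subset\mathcal C+\Z$, we have $x+t(a+\mathcal C)\subset s_kE_k$. Hence $\limsup_{t\downarrow0}A_t\mathbf 1_E(x)=1$ for every $x$, although $\mathbf 1_E$ vanishes on a set of positive measure.
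\end{proof}

\end{document}
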